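# Abhyankar's inertia conjecture: the wild part for all finite groups, and the full conjecture for alternating groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be a $p$-subgroup whose conjugates generate a finite group $G$. We prove that $P$ is the inertia group at infinity of a connected étale $G$-cover of the affine line in characteristic $p$. This is the wild part of Abhyankar's inertia conjecture. We also prove the full conjecture, including its tame part, for every simple alternating group in every characteristic.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$. For finite groups $I\le G$, call $(G,I)$ *realizable* if some connected $G$-Galois cover of $\mathbf P^1_k$ is étale over $\mathbf A^1$ and has $I$ as an inertia group over $\infty$. In that case $I=P\rtimes C$, where $P$ is a $p$-group, $C$ is cyclic of order prime to $p$, and $\langle P^G\rangle=G$.

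Abhyankar's **inertia conjecture** ([Ab, §16], [HOPS, Conjectures 4.1–4.2]) says that these conditions are sufficient. The case $C=1$ is its **wild part**, also called the purely wild inertia conjecture.

**Previous results.** The wild part was known in the following cases.

- $P$ is a Sylow subgroup (Raynaud and Harbater; see [R1], [HOPS]).
- $G=\mathrm{PSL}_2(\ell)$ with $\ell$ prime and $p\ge7$ (Obus [O2]).
- $G$ is a product of simple alternating groups with $p$ odd, or a product of certain symmetric or alternating groups with $p=2$ (Das–Kumar [DK], Das [D2]). Das also showed that the wild part passes to products of perfect groups.

The full conjecture was known for the following simple groups.

- $A_p$ and $\mathrm{PSL}_2(p)$ (Bouw–Pries [BP]).
- $A_{p+2}$ for odd $p\equiv2\pmod 3$ (Muskat–Pries [MP]).
- $A_{p+1},A_{p+3},A_{p+4}$ for the same primes, and $A_{p+5}$ under further restrictions (Das [D1]).
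- Some sporadic cases, such as $M_{11}$ with $p=11$ (Bisogno [Bi]).

**New results.**

**Theorem A.** *Let $G$ be any finite group and $P$ a $p$-subgroup with $\langle P^G\rangle=G$. Then $(G,P)$ is realizable.*

**Theorem B.** *The full inertia conjecture holds for $A_n$, for all $n\ge5$ and all primes $p\le n$.*

Theorem A also gives the generalized purely wild inertia conjecture of Das [D1].

**Corollary C.** *Let $P_1,\dots,P_r$ be $p$-subgroups whose conjugates together generate $G$, and let $a_1,\dots,a_r\in\mathbf P^1(k)$ be distinct. Some connected $G$-cover of $\mathbf P^1$ is étale outside the $a_i$ and has $P_i$ as an inertia group over $a_i$ for each $i$.*

Theorem A uses the classification of finite simple groups, in Lemma 4.1 only. The tame part for general $G$ remains open.

**Method.** Song, Wen and Zhang [SWZ] solved the Hurwitz existence problem in prime degree by building on Wewers's theory. They construct one explicit "tail" for each piece of the data, conjugate the tails in $S_p$ so that they share one wild inertia group, and attach them to a central tame cover.

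Proposition 5.1 is a similar construction in equal characteristic. The common wild group is an elementary abelian group $Q$, and the central tame cover is arbitrary. The new point is that the central datum can be given a pole only along a small subgroup $P\le Q$. The resulting cover then has less wild inertia than its tails. This yields Theorem B.

For Theorem A, we join covers with a common wild group by Raynaud's patching until only groups with cyclic Sylow subgroups remain. For those we use the correspondence between three-point covers and primitive tails, in the direction opposite to [SWZ], as in [BP] and [O2].

## 2. Tools

Let $\Pi=\pi_1(\mathbf A^1_k)$. Let $\Gamma$ be the absolute Galois group of $k((1/x))$, with a fixed map $\Gamma\to\Pi$. Then $(G,I)$ is realizable exactly when some surjection $\rho:\Pi\to G$ has $\rho(\Gamma)=I$. A group is *quasi-$p$* if it is generated by $p$-elements. Every finite quotient of $\Pi$ is quasi-$p$.

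We use two standard operations.

*Specialization.* A connected Galois cover over an algebraically closed extension of $k$ spreads out over a $k$-variety. A general closed fibre is a connected cover over $k$ with the same group and the same inertia groups.

*Kummer pullback.* Take a connected Galois cover with quasi-$p$ group that is étale over $\mathbf G_m$ and tame at $0$. Its pullback by $x\mapsto x^m$, with $p\nmid m$, is connected. For suitable $m$, Abhyankar's lemma shows that the pullback is étale over $\mathbf A^1$ and that its inertia at $\infty$ is the original wild inertia group.

We quote the following results.

**(F1)** [R1] Every quasi-$p$ group is a quotient of $\Pi$.

**(F2)** [R1, Theorem 2.2.3] Let $P\le G$ be a $p$-subgroup. If $G=\langle P,G_1,\dots,G_r\rangle$ and each $(G_i,P_i)$ is realizable with $P_i\le P$, then $(G,P)$ is realizable.

**(F3)** [Ha, Theorem 3.6] Let $I'\le I\le G$, where $I$ has a normal Sylow $p$-subgroup with cyclic quotient and $[I:I']$ is a power of $p$. If $(G,I')$ is realizable, so is $(G,I)$.

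**(F4)** The groups $\Pi$ and $\Gamma$ have cohomological dimension at most one (for $\Pi$ see [Se]). So homomorphisms from them lift along surjections of finite groups.

**(F5)** [SGA1, XIII] If $w_0,\dots,w_r$ have product $1$ and generate a $p'$-group $H$, there is a connected $H$-cover of $\mathbf P^1_k$, étale outside $r+1$ points, with inertia groups $\langle w_i\rangle$ over them.

**(F6)** ([R2], [O1, §2, Corollary 3.15, Lemma 4.2]; see also [O2, §2.2].) Let $G$ have cyclic Sylow $p$-subgroups. Consider the stable reduction of a connected three-point $G$-cover in characteristic $0$.

- A branch point specializes to an étale component exactly when its index is prime to $p$.
- If the reduction is bad, that component is a *primitive tail*. A component above it is a Galois cover of $\mathbf P^1_k$ whose group is a subgroup of $G$.
- This cover has two branch points. At one, the inertia is that of the given branch point. At the other, the wild inertia has order $p^a$ with $a\ge1$, and the largest upper jump $\sigma$ satisfies $p^{a-1}/(p-1)\le\sigma\le1$.

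The upper bound on $\sigma$ comes from the vanishing cycles formula. The two bounds force $a=1$.

**Artin–Schreier torsors.** Let $V$ be a finite $\mathbf F_p[H]$-module and $Z\to U$ an $H$-torsor. On $V\otimes\mathcal O(Z)$ put $F=1\otimes\mathrm{Frob}$ and $\wp=F-1$. For $f\in(V\otimes\mathcal O(Z))^H$, the equation $\wp(y)=f$ defines a $V\rtimes H$-torsor $Z[f]$ over $U$. It depends only on $f$ modulo $\wp$ of invariant elements. If $U$ is the spectrum of a field, additive Hilbert 90 shows that every $V\rtimes H$-torsor with quotient $Z$ has this form.

The next lemma is well known from work of Katz and Harbater.

**Lemma 2.1.** *For a finite $\mathbf F_p[\Pi]$-module $V$, every cocycle $\Gamma\to V$ is the restriction of a cocycle on $\Pi$.*

*Proof.* Coboundaries extend, so we may work with cohomology classes. Let $Z\to\mathbf A^1$ be an étale $H$-cover trivializing $V$. Put $A=(V\otimes\mathcal O(Z))^H$ and $B=A\otimes_{k[x]}k((1/x))$. Then $H^1(\Gamma,V)=B/\wp B$, and elements of $A$ give classes that extend to $\Pi$.

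Let $B^+\subset B$ be the lattice of elements vanishing at all points over $\infty$. Then $B^+\subset\wp B$. The $k$-space $B/(A+B^+)$ is finite-dimensional and $F$ acts on it $p$-linearly, so $\wp$ is surjective on it. Hence $B=A+\wp B$. ∎

## 3. Proof of Theorem A

Choose a counterexample $(G,P)$ with $|G|$ minimal, and then with $|P|$ minimal. By (F1), Kummer pullback and (F2), $P$ is not a Sylow subgroup.

Call $H\le G$ *$P$-generated* if $H=\langle(H\cap P)^H\rangle$. Minimality and (F2) give:

$$G\text{ is not generated by proper }P\text{-generated subgroups.}\tag{$*$}$$

For $P\le H\le G$, put $H_0=H$ and $H_{i+1}=\langle P^{H_i}\rangle$. Let $H^*$ be the last term of this series. It is subnormal in $H$, contains $P$, and is $P$-generated. If $N\trianglelefteq G$ and $HN=G$, then $H^*N=G$. Indeed, if $H_iN=G$, then $H_{i+1}N$ is normal in $G$ and contains $P$.

### Step 1. $G=NP$ for every minimal normal subgroup $N$

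Suppose $NP\ne G$. We first find a proper subgroup $H\ge P$ with $HN=G$.

If $N$ is nonabelian, then $P$ normalizes a nontrivial Sylow subgroup of $N$. To see this, use the prime $p$ if it divides $|N|$, and any prime divisor of $|N|$ otherwise. In both cases the number of Sylow subgroups is prime to $p$. By the Frattini argument, the normalizer in $G$ of this Sylow subgroup can serve as $H$.

Suppose $N$ is abelian. By minimality there is a surjection $\bar\rho:\Pi\to G/N$ with $\bar\rho(\Gamma)=PN/N$. Lift it to $\rho:\Pi\to G$ by (F4). We can arrange that $\rho(\Gamma)\le P$ while keeping $\rho(\Pi)N=G$:

- If $N$ is a $p'$-group, apply a Kummer pullback and conjugate inside $NP$.
- If $N$ is a $p$-group, lift $\bar\rho|_\Gamma$ to $\tau:\Gamma\to P$ by (F4). Then $\tau=c\cdot\rho|_\Gamma$ for a cocycle $c:\Gamma\to N$. Extend $c$ by Lemma 2.1 and replace $\rho$ by $c\rho$.

Put $H=\langle\rho(\Pi),P\rangle$. By (F2), $(H,P)$ is realizable, so $H\neq G$.

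In all cases replace $H$ by $H^*$. Now $H$ is proper and $P$-generated, $HN=G$, and $H$ is not normal.

If $N$ is a $p$-group, then $H$ is a maximal subgroup complementing $N$. Take $1\ne n\in C_N(P)$. Then $H^n\ne H$ is also $P$-generated, and $G=\langle H,H^n\rangle$. This contradicts $(*)$.

Otherwise put $N_1=[N,P]\trianglelefteq N$. If $N_1=1$, then $N$ is central and $H$ is normal, so $N_1\ne1$. We have $[N_1,P]=N_1$. For abelian $N$ this follows from coprime action. For nonabelian $N$ it follows from the $P$-invariant decomposition $N=N_1\times C_N(N_1)$.

So $N_1P\le NP$ is proper and $P$-generated. Since $G=NH$, we have $\langle N_1^H\rangle=N$. Thus $G=\langle H,N_1P\rangle$, again contradicting $(*)$. This proves Step 1.

Since $P$ is not Sylow, $N$ is neither a $p$-group nor a $p'$-group. Thus $N$ is nonabelian. As $G/N$ is a $p$-group, $N$ is the only minimal normal subgroup, and $C_G(N)=1$.

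### Step 2. $|P|=p$

Take $z\in Z(P)$ of order $p$. The group $[N,z]$ is nontrivial and normal in $NP=G$, so it equals $N$. Hence $N\langle z\rangle$ is generated by its own conjugates of $z$, and is therefore $P$-generated. Together with $P$ it generates $G$, so $(*)$ forces $N\langle z\rangle=G$. Minimality of $|P|$ and (F2) now give $P=\langle z\rangle$.

### Step 3. $P$ lies in a unique maximal subgroup

This is a form of Wielandt's zipper lemma; compare [GT]. We follow the method of Bartels [Is, §9D].

For a conjugate $A$ of $P$, let $Y(A)$ be generated by all proper subgroups $H$ with $A\le H=\langle A^H\rangle$. By $(*)$, $Y(A)\ne G$. Also $Y(A^g)=Y(A)^g$. For $H\le G$ put
$$\mathcal Y(H)=\{Y(A): A\le H,\ A\text{ conjugate to }P\}.$$
The group $G$ acts transitively on $\mathcal Y(G)$.

Let $M\ge P$ be maximal in $G$, and let $S$ be a Sylow $p$-subgroup of $M$.

We claim that $\mathcal Y(M)=\mathcal Y(S)$. Given $A\le M$, form $M^*$ with respect to $A$. It lies in $Y(A)$ and is subnormal in $M$, so $S\cap M^*$ is Sylow in $M^*$. Thus $A^g\le S$ for some $g\in Y(A)$, and $Y(A^g)=Y(A)$.

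Next, $\mathcal Y(S)\ne\mathcal Y(G)$. Otherwise $Z(S)$ acts trivially on $\mathcal Y(G)$, so the kernel of the action contains $N$. Then $Y(P)$ is normal in $NP=G$, which is impossible.

It follows that $M$ is the stabilizer of the set $\mathcal Y(S)$. So $S$ determines $M$. Also $N_G(S)\le M$, so $S$ is Sylow in $G$.

Suppose $P$ lies in distinct maximal subgroups $M,M'$. Choose them, and a $p$-subgroup $R$ with $P\le R\le M\cap M'$, so that $|R|$ is as large as possible. By the above, $R$ is Sylow in neither $M$ nor $M'$. Since $R$ is not normal in $G$, some maximal subgroup $M''$ contains $N_G(R)$. Both $M\cap M''$ and $M'\cap M''$ contain $p$-subgroups properly containing $R$. Hence $M=M''=M'$, a contradiction.

### Step 4. The Sylow $p$-subgroups of $G$ are cyclic

Let $M$ be the unique maximal subgroup containing $z$. It does not contain $N$.

If $p=2$, every $\langle z,z^g\rangle$ is solvable, hence proper. Then $M$ contains all conjugates of $z$, which is absurd. So $p$ is odd.

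If $N$ is not simple, $P$ permutes its $p$ simple factors regularly. Every proper subgroup of one factor then generates a proper subgroup together with $P$. This gives $N\le M$, which is false. So $N$ is simple, and Lemma 4.1 below applies.

### Step 5. The cyclic case

A finite group is not the union of the conjugates of a proper subgroup. So we can choose $y\in G$ lying in no conjugate of $M$. Then $G=\langle z,y\rangle$.

The order of $y$ is prime to $p$. Otherwise $y$ would centralize a subgroup of order $p$. All such subgroups are conjugate to $P$, and $N_G(P)\le M$.

Take a three-point $G$-cover in characteristic $0$ with branch cycles $z,\ y,\ (zy)^{-1}$. By (F6), the first two branch points specialize to different components, so the reduction is bad.

The primitive tail of the second point gives a connected Galois cover with group $G_1\le G$, étale over $\mathbf G_m$. Its inertia at $0$ is conjugate to $\langle y\rangle$, and its wild inertia at $\infty$ has order $p$. After conjugation, that wild inertia group is $P$.

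Since $G_1$ contains a conjugate of $y$, it is not contained in $M$. Hence $G_1=G$. A Kummer pullback realizes $(G,P)$, a contradiction. ∎

## 4. Elements of prime order in a unique maximal subgroup

Related classifications appear in [BBGT] and [GTT]. We prove the statement we need directly.

**Lemma 4.1.** *Let $G=L\langle z\rangle$ be almost simple with socle $L$, where $z$ has odd prime order $p$. If $z$ lies in a unique maximal subgroup $M$, then $G$ has cyclic Sylow $p$-subgroups.*

*Proof.* Suppose a Sylow subgroup $S\ni z$ is not cyclic. The group $M$ contains $S$ and every proper $z$-invariant subgroup of $L$. So such subgroups do not generate $L$.

**Alternating groups.** Here $G=A_n$ with $n\ge2p$.

Suppose $z$ has at least three orbits. Fix two letters $a,b$ in one orbit. Every group $\langle z,(a\,b\,c)\rangle$ is intransitive, yet these groups generate $A_n$.

Otherwise $z$ has two orbits, each of length $p$. Then $M$ contains $A_p\times A_p$ and the stabilizer of a $z$-invariant partition into $p$ pairs. These generate $A_n$.

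**Sporadic groups and ${}^2F_4(2)'$.** Here $G=L$, and $G$ has only one class of maximal subgroups of index prime to $p$. The lists in [ATLAS] show that, for odd $p$ with $p^2$ dividing $|G|$, this happens only for $J_3$ with $p=3$.

In that case $|M|=1944$. But an element of class 3A lies in $3\times A_6$, and an element of class 3B lies in $\mathrm{PSL}_2(19)$. Neither group fits in $M$.

**Lie type in characteristic $p$.** The element $z$ normalizes a Borel subgroup $B$ of $L$. If the twisted rank is at least two, then $z$, having odd order, has at least two orbits on the nodes of the diagram. So proper $z$-invariant parabolic subgroups generate $L$.

In rank one, $M\cap L=B$. If $z\notin L$, then $z$ is conjugate to a field automorphism [GLS, 4.9.1], so it normalizes a second Borel subgroup.

If $z\in L$, then $z$ lies in a proper subgroup with no normal Sylow $p$-subgroup, which cannot lie in $B$. We may take:

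- $\mathrm{PSL}_2(p)$ in $\mathrm{PSL}_2(q)$, where $q>p$;
- $\mathrm{SL}_2(q)$ or $\Omega_3(q)$ in $\mathrm{PSU}_3(q)$;
- ${}^2G_2(3)$ in ${}^2G_2(q)$, where $q>3$.

**Lie type in characteristic $\ell\ne p$.** Suppose $z$ normalizes a nontrivial $\ell$-subgroup of $L$. By the Borel–Tits theorem [GLS, 3.1.3], it normalizes a proper parabolic subgroup. The number of opposite parabolics is a power of $\ell$, so $z$ normalizes one of them too. The two generate $L$, a contradiction. In particular $C_L(z)$ is an $\ell'$-group.

Field, graph and graph-field automorphisms of odd prime order centralize nontrivial $\ell$-elements [GLS, §§4.7, 4.9]. So $z$ is inner-diagonal. It is a semisimple element of the adjoint algebraic group, and its connected centralizer is a torus.

Let $h$ be the Coxeter number. A regular element of order $p$ in the adjoint group has all its Kac coordinates positive, so $p\ge h$. Every prime dividing the order of the Weyl group is at most $h$, and $h$ is odd only in type $A_{h-1}$. Hence either $p$ does not divide the order of the Weyl group, or $L=\mathrm{PSL}_p^\epsilon(q)$. Here $\epsilon=1$ denotes the linear group and $\epsilon=-1$ the unitary group.

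In the first case, $G=L$ and $S$ lies in a torus. In the second case, if $p\nmid q-\epsilon$, then again $G=L$ and $S$ is abelian. Indeed, a nonabelian $p$-subgroup of $\mathrm{GL}^\epsilon_p(q)$ would contain a scalar of order $p$.

When $S$ is abelian, $z\in N_G(R)$ for all $1\ne R\le S$. So $M$ contains these normalizers and is strongly $p$-embedded. By [GLS, Theorem 7.6.1], $L$ is then one of the following: a rank one group in characteristic $p$, $A_{2p}$, a sporadic group, ${}^2F_4(2)'$, or $\mathrm{PSL}_3(4)$ with $p=3$. All but the last have been treated.

There remains $L=\mathrm{PSL}_p^\epsilon(q)$ with $p\mid q-\epsilon$, which includes $\mathrm{PSL}_3(4)$. A lift of $z$ to $\mathrm{GL}^\epsilon_p(q)$ has distinct eigenvalues. Its characteristic polynomial is therefore $X^p-\lambda$, with $\lambda\in\mu_{q-\epsilon}$.

If $\lambda$ is a $p$-th power in $\mu_{q-\epsilon}$, the eigenlines are rational, and nondegenerate if $\epsilon=-1$. Their stabilizers are distinct $z$-invariant maximal subgroups of $L$, a contradiction.

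Otherwise $z$ is irreducible and $G=\mathrm{PGL}^\epsilon_p(q)$. Then $z$ lies in the normalizer of a Singer torus. This normalizer is maximal in $G$ ([KL], [BHR]), so it is $M$. Its order $p(q^p-\epsilon)/(q-\epsilon)$ has $p$-part $p^2$. But $|S|\ge p^p$, contradicting $S\le M$. ∎

## 5. Assembling tails

Let $Q\le G$ be a $p$-subgroup and $w\in N_G(Q)$ a $p'$-element. A **$Q$-tail for $w$** is a homomorphism $\rho:\Pi\to G$, not necessarily surjective, such that
$$\rho(\Gamma)\le Q\langle w\rangle\quad\text{and}\quad Q\,\rho(\Gamma)=Q\langle w\rangle.$$
Whether $w$ has a $Q$-tail depends only on the $N_G(Q)$-conjugacy class of $\langle w\rangle$.

**Proposition 5.1.** *Let $Q\rtimes H\le G$, with $Q$ an elementary abelian $p$-group. Let $Z\to\mathbf P^1_k$ be a connected tame $H$-cover with an inertia group $\langle\beta\rangle$ over $\infty$. Suppose that the inertia generators over all finite branch points have $Q$-tails. Let $P\le Q$ be a $\beta$-invariant subgroup with $\langle P^H\rangle=Q$.*

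*Then $\beta$ has a $P$-tail. If $(G,P)$ is realizable, this tail can be chosen surjective.*

*Proof.* Let $a_1,\dots,a_r\in k$ be the finite branch points together with one unbranched point. Choose $\xi_i\in Z$ over $a_i$, with stabilizer $C_i$ of order $m_i$. Choose a formal parameter $s_i$ at $\xi_i$ with $s_i^{m_i}=x-a_i$. Let $\xi_\infty$ be a point over $\infty$ with stabilizer $\langle\beta\rangle$, and let $Z^\circ$ be the preimage of $\mathbf A^1$.

*Normalizing the tails.* Let $T_i$ be the $G$-torsor over the $u$-line given by a $Q$-tail for a generator of $C_i$. At the unbranched point, use a cover realizing $(G,P)$ if there is one, and the trivial torsor otherwise.

Over $k((1/u))$, the torsor $T_i$ is induced from a $Q\rtimes C_i$-torsor
$$v^{m_i}=u,\qquad \wp(y)=g_i(v),\qquad g_i\in\big(Q\otimes k((1/v))\big)^{C_i}.$$
After a Kummer pullback of degree prime to $pm_i$, we may assume that $C_i$ acts on $v$ and on $s_i$ by the same character.

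The map $\wp$ is surjective on $(Q\otimes k[[1/v]])^{C_i}$, because $p\nmid m_i$. So we may take $g_i=\sum_{j=1}^d g_{ij}v^j$, with one $d$ for all $i$. Each term is $C_i$-invariant.

*The central datum.* Put $J=\prod_\xi\mathcal O_{Z,\xi}/\mathfrak m_\xi^{d+1}$, where $\xi$ runs over all points above the $a_i$. Let $\operatorname{Tr}=\sum_{h\in H}h$. The stabilizers of these points have order prime to $p$, so
$$\operatorname{Tr}(Q\otimes J)=(Q\otimes J)^H.$$
Moreover $\operatorname{Tr}(h\pi\otimes a)=\operatorname{Tr}(\pi\otimes h^{-1}a)$ for $\pi\in P$. Since $Q=\sum_h hP$, we get
$$\operatorname{Tr}(P\otimes J)=(Q\otimes J)^H.$$

The curve $Z\setminus\{\xi_\infty\}$ is affine, so its coordinate ring $A$ surjects onto $J$. Hence there are elements
$$f_{ij}\in\operatorname{Tr}(P\otimes A)\subset(Q\otimes\mathcal O(Z^\circ))^H$$
whose $d$-jet is $g_{ij}s_i^j$ at $\xi_i$ and zero at every $\xi_{i'}$ with $i'\ne i$.

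For $a\in A$, the function $ha$ can have a pole at $\xi_\infty$ only if $h\in\langle\beta\rangle$. Since $\beta$ preserves $P$, **the polar part of $f_{ij}$ at $\xi_\infty$ has coefficients in $P\otimes k$.**

Let $K$ be the completed algebraic closure of $k((t))$. Put
$$f=\sum_{i,j}t^{-j}f_{ij}.$$
Let $Y_0\to\mathbf P^1_K$ be the $G$-cover induced from $Z_K[f]$. It is étale outside the $a_i$ and $\infty$.

*Gluing.* Choose $R\in|K^\times|$ with $R>1$ and $|t|R^{d+1}<1$. Near $\xi_i$ put $s_i=tv$, so that $x-a_i=t^{m_i}u$. The closed discs $|u|\le R^{m_i}$ around the $a_i$ are disjoint. On the circle $|v|=R$, the jet conditions give
$$|f-g_i(v)|\le|t|^{-d}(|t|R)^{d+1}<1.$$
Thus $f-g_i$ is $\wp$ of the convergent invariant series $-\sum_{n\ge0}F^n(f-g_i)$.

Elements of $k((1/u))$ converge on the circle $|u|=R^{m_i}$. Therefore $Y_0$ and $T_{i,K}$ are isomorphic $G$-torsors on that circle. Replace $Y_0$ by $T_{i,K}$ over the $i$-th disc, for every $i$. By rigid GAGA we obtain an algebraic $G$-cover $Y\to\mathbf P^1_K$, étale over $\mathbf A^1$.

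*Inertia and connectedness.* At $\xi_\infty$, expand $f$ in a parameter on which $\beta$ acts by a scalar. The regular part of $f$ is $\wp$ of an invariant power series, and the polar part has coefficients in $P\otimes K$. So an inertia group of $Y$ lies in $P\langle\beta\rangle$ and surjects onto $\langle\beta\rangle$.

If some $T_i$ is connected, then $T_{i,K}$ is connected over $|u|\le1$, because its reduction is $T_i$. Then $Y$ is connected. In either case, specializing the relevant component of $Y$ to $k$ finishes the proof. ∎

**Corollary 5.2.** *Let $Q\rtimes W\le G$, with $Q$ an elementary abelian $p$-group. If $w_1,\dots,w_r\in W$ have $Q$-tails and generate a $p'$-group, then $w_1\cdots w_r$ has a $Q$-tail.*

*Proof.* Apply (F5), and then Proposition 5.1 with $P=Q$. ∎

We also need Harbater's standard *connected sum*. Suppose $H=\langle H_1,\dots,H_r\rangle$, and let $Y_i$ be connected $H_i$-covers of the projective $u$-line, unbranched at $u=\infty$. Each $Y_i$ splits over the circle $|u|=R$ for $R>1$.

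Put $u=(x-a_i)/t$ with $|t|R<1$. Glue the induced covers of the discs $|u|\le R$ to the trivial $H$-torsor outside, so that the identity sheet meets each $Y_i$. The component containing that sheet is stabilized by every $H_i$. After specialization we get a connected $H$-cover whose branch points and inertia groups are those of the $Y_i$. A branch point at $u=0$ lands at $a_i$.

*Proof of Corollary C.* Change coordinates so that all $a_i$ are finite. Let $H_i$ be the group $G^*$ of Section 3, formed with respect to $P_i$. By Wielandt's theorem, the join of the subnormal subgroups $H_i$ is subnormal. Its normal closure is $G$, so it equals $G$. Realize each $(H_i,P_i)$ by Theorem A, move its branch point to $u=0$, and take the connected sum. ∎

## 6. Proof of Theorem B

Let $I=P_1\rtimes\langle\beta\rangle\le A_n$, where $P_1\neq1$ is a $p$-group and $\beta$ is a $p'$-element. Choose a minimal nontrivial $\beta$-invariant subgroup $P\le Z(P_1)$. It is an irreducible $\mathbf F_p[\beta]$-module.

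By (F3), it suffices to find a $P$-tail for $\beta$ that surjects onto $A_n$. By Theorem A, $(A_n,P)$ is realizable, so the last clause of Proposition 5.1 is available.

Any homomorphism $\Pi\to S_n$ with even wild inertia lands in $A_n$. Its sign character is tame at $\infty$, hence trivial.

### 6.1. Blocks

Call the nontrivial $P$-orbits *blocks*, and let $\Omega_0$ be the set of letters fixed by $P$.

Let $B$ be a block lying in a $\beta$-cycle of $e$ blocks. The $p'$-element $\beta^e$ acts affinely on $B$, so it fixes a point. This identifies $B$ with a quotient of $P$.

The image of $\mathbf F_p[\beta^e]$ in $\operatorname{End}(P)$ is a field, and $B$ is a vector space over it. So we may identify $B$ with a finite field $\mathbf F_q\subset k$, on which $P$ acts by all translations and $\beta^e$ acts by a scalar. Transport this identification around the cycle by $\beta$. Define:

- $\widetilde Q$, the product of the translation groups of the blocks, and $Q=\widetilde Q\cap A_n$;
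- $T$, the product of the multiplicative groups of the blocks;
- $W$, the group of permutations that preserve $\Omega_0$ and send blocks to blocks of the same size by maps $\eta\mapsto c\eta$.

Then $P\le Q$ and $\beta\in W$, and $\widetilde Q\rtimes W\le S_n$.

### 6.2. A local computation

Fix $\sigma_0\in\Gamma$ that topologically generates the tame quotient. For $\nu\in\mathbf Q$, let $\psi_\nu(\sigma)\in k^\times$ be the residue of $\sigma(a)/a$, where $a$ is algebraic over $k((1/x))$ and $|a|=|x|^\nu$. The character $\psi_\nu$ is tame and independent of $a$. The element $\theta_q=\psi_{1/(q-1)}(\sigma_0)$ generates $\mathbf F_q^\times$.

**Lemma 6.1.** *Let $q>1$ be a power of $p$, and let*
$$\varphi=y^{eq}+y^s+(\text{terms of degree}<s)\in k[y,y^{-1}],\qquad e\ge1,\quad p\nmid es,\quad s<eq.$$
*The $eq$ roots of $\varphi(y)=x$ with $|y|>1$ form $e$ copies of $\mathbf F_q$, which $\Gamma$ permutes by affine maps. Wild inertia acts by translations on each copy, and $\sigma_0$ permutes the copies cyclically. If $e=1$, the multiplier of $\sigma_0$ is $\theta_q^{s-1}$.*

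*Proof.* For such a root $y$, write $\varphi(y(1+\varepsilon))-\varphi(y)=\sum_{j\ge1} c_j\varepsilon^j$. The leading terms of $c_1$ and $c_q$ are $sy^s$ and $ey^{eq}$. Also $|c_j|\le|y|^s$ for $j<q$, and $|c_j|\le|y|^{eq}$ for all $j$.

Choose $\lambda$ with $\lambda^{q-1}=-(s/e)y^{s-eq}$. Put $\varepsilon=\lambda\eta$ and divide by $c_q\lambda^q$. The series then reduces to $\eta^q-\eta$. By the Newton polygon, exactly $q$ roots $y'$ satisfy $|y'-y|<|y|$. The residues of $(y'-y)/(y\lambda)$ identify them with $\mathbf F_q$.

In these coordinates $\Gamma$ acts by affine maps. It permutes the $e$ classes through $\psi_{1/(eq)}$, which has order $e$. An element fixing a class has multiplier equal to the residue of $\sigma(y\lambda)/(y\lambda)$. This is $1$ on wild inertia.

If $e=1$, then $|y\lambda|^q=|x|^{(s-1)/(q-1)}$. So the multiplier $\mu\in\mathbf F_q^\times$ of $\sigma_0$ satisfies $\mu=\mu^q=\theta_q^{s-1}$. ∎

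### 6.3. The tails

We use the following covers $x=\varphi(y)$, most of which are among Abhyankar's trinomials. Identify their sheets with letters so that the copies of $\mathbf F_q$ in Lemma 6.1 become blocks. The last column describes the image $w$ of $\sigma_0$ in $W$. It fixes all other letters.

| | $\varphi$ | conditions | $w$ |
|---|---|---|---|
| (a) | $y^{eq}+y$ | $e>1$, $p\nmid e$ | permutes $e$ blocks of size $q$ cyclically |
| (b) | $y^q+y^{-e}$ | $p\nmid e$ | $\theta_q^{-e-1}$ on one block, and an $e$-cycle on $\Omega_0$ |
| (c) | $y^q+y^s$ | $1<s<q$, $p\nmid s$ | $\theta_q^{s(s-1)}$ on one block |
| (d) | $y^q+y^2+y^{-q'}$ | $p$ odd | $(\theta_q,\theta_{q'}^{-3})$ on two blocks |

In (a), (b) and (d), the derivative has no zero away from the poles, so the cover is étale over $\mathbf A^1$. In (d), apply Lemma 6.1 to both $y$ and $1/y$. In (c), the only finite ramification is at $y=0$, with index $s$. We remove it by pulling back along $x\mapsto x^s$, and the table records the result.

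For odd $p$ we have $Q=\widetilde Q$, so these are $Q$-tails. For $p=2$, translations of blocks of size at least $4$ are even. Only $q=2$ needs attention.

*Tail (a) with $q=2$.* By Riemann–Hurwitz, the permutation representation has Swan conductor $2e-1$. Wild inertia acts on the blocks through $e$ conjugate characters, so each has break $(2e-1)/e$. The sign character is their product, so its break is less than $2e-1$.

The sign character has a unique Artin–Schreier polynomial in $x$ with only odd exponents. The cover is invariant under $(x,y)\mapsto(\zeta x,\zeta y)$ for $\zeta^{2e-1}=1$, so these exponents are divisible by $2e-1$. The polynomial is therefore zero, and (a) is a $Q$-tail.

*Tail (b) with $q=2$.* Use a larger block if one exists. Otherwise there is a second block of size $2$, because $P\le A_n$. Let $\Pi$ act on that block through the sign character. This gives a $Q$-tail with the same $w$.

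**The elements of $T$ that have $Q$-tails generate $T\cap A_n$.** For odd $p$, tail (c) with $s=2$ gives the squares on each block. Tail (d) gives nonsquares on any two blocks.

For $p=2$ and $q\ge8$, tail (c) with $s=3,5$ gives $\theta_q^6$ and $\theta_q^{20}$, which generate $\mathbf F_q^\times$. For $q=4$, use (b) with $e=1$. Its fifth sheet is fixed by $\Gamma$, so it may be identified with any letter outside the block.

**The element $\beta$ has a $Q$-tail.** Write $\beta=c_1\cdots c_r$, where each $c_i$ is the restriction of $\beta$ to one cycle of blocks or one cycle in $\Omega_0$. The group $E=T\langle c_1,\dots,c_r\rangle$ has order prime to $p$.

Let $E_0\le E\cap A_n$ be generated by the elements of $E$ that have $Q$-tails. It contains $T\cap A_n$. By (a) and (b), it meets each coset $Tc_i$. Hence $E_0=E\cap A_n$, which contains $\beta$. Corollary 5.2 gives the claim.

### 6.4. From $Q$ to $P$ when $|P|>2$

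Let $H\le W$ be generated by all $p'$-elements that have $Q$-tails. A connected sum of cyclic covers gives a connected tame $H$-cover whose inertia generators all have $Q$-tails. Since $\beta$ is one of these elements, we may assume that the inertia at $\infty$ is $\langle\beta\rangle$.

By Proposition 5.1, it remains to prove that $Q_0=\langle P^H\rangle$ equals $Q$.

Let $B$ be a block of size greater than $3$. Then $H$ contains a scalar $c\ne1$ supported on $B$. Applying $c-1$ to $P$ shows that $Q_0$ contains all translations of $B$.

*Blocks of size $3$.* Let $B$ be such a block.

- If there is a larger block $B'$, apply $\tau-1$ to $P$, where $\tau\in T\cap A_n$ is $-1$ on $B$, a nonsquare on $B'$, and trivial elsewhere. This gives the translations of $B$, since we already have those of $B'$.
- If there are two more blocks $B',B''$ of size $3$, apply $(\tau'-1)(\tau''-1)$. Here $\tau'$ is $-1$ on $B\cup B'$ and $\tau''$ is $-1$ on $B\cup B''$. This isolates $B$.
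- If there are exactly two blocks, both of size $3$, take $w$ from (a) with $e=2$. Then $w^2=\pm1$ on both blocks. If $w^2=1$, then $w$ is a product of three transpositions, which is odd. So $w^2=-1$, and $w$ acts irreducibly on $Q=\mathbf F_3^2$.
- If $B$ is the only block, then $P=Q$.

*Blocks of size $2$.* Suppose there are $b>0$ of them. By irreducibility, $P$ embeds in the even-weight subspace of $\mathbf F_2^b$. Since $|P|>2$, we have $b\ge3$, and the image contains a nonconstant vector $v$.

By (a), $H$ contains all $3$-cycles of these blocks. For a suitable $3$-cycle $c$, the vector $v+cv$ has weight two. Its conjugates span the even-weight subspace.

Thus $Q_0=Q$ in every case.

### 6.5. The case $|P|=2$

Now $P=\langle z\rangle$, where $z$ is a product of an even number $b$ of transpositions. The group $W=S_b\times\operatorname{Sym}(\Omega_0)$ centralizes $z$.

It suffices to give a $P$-tail for every cycle of odd length $e\ge3$ in either factor. Corollary 5.2 then handles products of disjoint cycles, and in particular $\beta$. A final application of Proposition 5.1, with $Q=P$ and the cyclic cover with group $\langle\beta\rangle$, makes the tail surjective.

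*Cycles on $\Omega_0$.* Use (b) with $q=2$, and let $\Pi$ act on each of the other $b-1$ blocks through the sign character.

*$3$-cycles of blocks.* Tail (b) with $q=2$ and $e=3$ gives $\Pi\to S_5$. Its inertia lies in $\langle(12)(345)\rangle$ and surjects onto the quotient of order $3$. Compose with the transitive embedding $S_5\to S_6$, which sends $(12)(345)$ to a $6$-cycle.

Identify this $6$-cycle with the product of a $3$-cycle of blocks and the restriction of $z$ to those three blocks. Let $\Pi$ act on the other $b-3$ blocks through the sign character. This is a $P$-tail.

*Cycles of $e\ge5$ blocks.* We use induction on $e$. Note that $e+1\le b$, since $b$ is even. Let $\omega\in k$ be a primitive cube root of unity, and put
$$\varphi(y)=\begin{cases}(y+1)^{e-2}(y+\omega)(y+\omega^2),&e\equiv3\pmod4,\\ (y+1)^{e-2}(y+\omega)^3(y+\omega^2)^{-1},&e\equiv1\pmod4.\end{cases}$$

All exponents are odd, so $\varphi'/\varphi=y^2/(y^3+1)$. The only ramification point not over $0$ or $\infty$ is therefore $y=0$.

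The exponents are congruent modulo $4$. So $\varphi=(1+y^3)^ag^4$, where $a$ is odd and $g$ is a unit at $0$. Hence the ramification index at $y=0$ is exactly $3$.

Thus $\varphi$ is tame and has degree at most $e+1$. The group $H$ of its Galois closure embeds in $S_b\le W$. Inertia at $\infty$ is generated by an $e$-cycle. The other inertia generators are products of disjoint odd cycles of length less than $e$, so they have $P$-tails by induction and Corollary 5.2. Proposition 5.1, with $Q=P$, gives a $P$-tail for the $e$-cycle.

This completes the proof of Theorem B. ∎

## References

- [Ab] S. S. Abhyankar, *Resolution of singularities and modular Galois theory*, Bull. AMS 38 (2001).
- [ATLAS] J. Conway, R. Curtis, S. Norton, R. Parker, R. Wilson, *Atlas of Finite Groups*, 1985.
- [BBGT] B. Baumeister, T. Burness, R. Guralnick, H. Tong-Viet, *On the maximal overgroups of Sylow subgroups of finite groups*, arXiv:2307.13976.
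- [BHR] J. Bray, D. Holt, C. Roney-Dougal, *The Maximal Subgroups of the Low-Dimensional Finite Classical Groups*, 2013.
- [Bi] D. Bisogno, *Abhyankar's inertia conjecture for some sporadic groups*, arXiv:2010.01455.
- [BP] I. Bouw, R. Pries, *Rigidity, reduction, and ramification*, Math. Ann. 326 (2003).
- [D1] S. Das, *On the inertia conjecture and its generalizations*, arXiv:2002.04934.
- [D2] S. Das, *Towards the generalized purely wild inertia conjecture for product of alternating and symmetric groups*, arXiv:2111.15495.
- [DK] S. Das, M. Kumar, *On the inertia conjecture for alternating group covers*, arXiv:1711.07756.
- [GLS] D. Gorenstein, R. Lyons, R. Solomon, *The Classification of the Finite Simple Groups, Number 3*, 1998.
- [GT] R. Guralnick, G. Tracey, *On the generalised Fitting height and insoluble length of finite groups*, Bull. LMS 52 (2020).
- [GTT] R. Guralnick, H. Tong-Viet, G. Tracey, *Weakly subnormal subgroups and variations of the Baer–Suzuki theorem*, arXiv:2402.00804.
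- [Ha] D. Harbater, *Abhyankar's conjecture and embedding problems*, J. reine angew. Math. 559 (2003).
- [HOPS] D. Harbater, A. Obus, R. Pries, K. Stevenson, *Abhyankar's conjectures in Galois theory: current status and future directions*, Bull. AMS 55 (2018).
- [Is] I. M. Isaacs, *Finite Group Theory*, 2008.
- [KL] P. Kleidman, M. Liebeck, *The Subgroup Structure of the Finite Classical Groups*, 1990.
- [MP] J. Muskat, R. Pries, *Alternating group covers of the affine line*, Israel J. Math. 187 (2012).
- [O1] A. Obus, *Vanishing cycles and wild monodromy*, IMRN (2012), arXiv:0910.0676.
- [O2] A. Obus, *Toward Abhyankar's inertia conjecture for $PSL_2(\ell)$*, arXiv:1010.2819.
- [R1] M. Raynaud, *Revêtements de la droite affine en caractéristique $p>0$ et conjecture d'Abhyankar*, Invent. Math. 116 (1994).
- [R2] M. Raynaud, *Spécialisation des revêtements en caractéristique $p>0$*, Ann. Sci. ENS 32 (1999).
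- [Se] J.-P. Serre, *Construction de revêtements étales de la droite affine en caractéristique $p$*, C. R. Acad. Sci. Paris 311 (1990).
- [SGA1] A. Grothendieck, *Revêtements étales et groupe fondamental*, Lecture Notes in Math. 224.
- [SWZ] J. Song, H. Wen, Z. Zhang, *The Hurwitz existence problem in prime degree*, arXiv:2609.20572.
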